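\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{Mainthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\oH}{\overline{H}}
\newcommand{\Cdim}{\operatorname{Confdim}}
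\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\wt}{\operatorname{wt}}

\title{The conformal dimension of hyperbolic free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Gromov boundary of every hyperbolic group $F_n\rtimes_\phi\Z$ has conformal dimension exactly two, and that it contains a Menger curve of the same conformal dimension. Both statements extend to hyperbolic mapping tori of injective endomorphisms. To prove them, we show that the conformal dimension of any hyperbolic group of rational cohomological dimension two is the critical exponent of its reduced $\ell^p$-cohomology in degree two. As an application, a cubulated hyperbolic group is virtually free-by-cyclic if and only if its boundary has topological dimension at most one and conformal dimension at most two.
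\end{abstract}

\section{Introduction}

Mapping tori of free groups are modelled on fibered $3$-manifolds, but much less is known about their large-scale geometry. Let $F_n=\la x_1,\dots,x_n\ra$ be a free group of rank $n\geq 2$, let $\phi$ be an injective endomorphism of $F_n$, and set
\[ G_\phi=\la\, x_1,\dots,x_n,t \mid t^{-1}x_it=\phi(x_i),\ 1\leq i\leq n\,\ra. \]
When $\phi$ is an automorphism, this is the free-by-cyclic group $F_n\rtimes_\phi\Z$. By a theorem of Brinkmann \cite{Bri00}, it is then hyperbolic if and only if $\phi$ is {\it atoroidal}.

The topology of the boundary is well understood for atoroidal automorphisms. The space $\p G_\phi$ has dimension one by Bestvina--Mess \cite{BM91}, and Kapovich--Kleiner \cite{KK00} showed that it is a Menger curve if $\phi$ is fully irreducible. Algom-Kfir--Hilion--Stark \cite{AHS21} proved that $\p G_\phi$ always contains the complete bipartite graph $K_{3,3}$, and they built such graphs explicitly from attracting and repelling trees. They proposed this as a step towards the quasi-conformal structure of $\p G_\phi$, which determines $G_\phi$ up to quasi-isometry \cite{Pau96}.

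The basic numerical invariant of that structure is the (Ahlfors regular) {\it conformal dimension} $\Cdim\p G_\phi$, which goes back to Pansu \cite{Pan89}. Work of Bourdon--Pajot \cite{BP03} and L\"uck \cite{Luc02} gives the lower bound $\Cdim \p G_\phi\geq 2$. We know of no earlier upper bound independent of $\phi$, and the topology gives none, since groups with Menger curve boundary can have arbitrarily large conformal dimension \cite{Bou97}. Kielak--Linton record the conformal dimension of hyperbolic virtually free-by-cyclic groups as unknown \cite[after Corollary 1.7]{KL24}. We show that the lower bound is sharp for every $\phi$.

\begin{Mainthm}
If $\phi$ is an injective endomorphism of $F_n$ and $G_\phi$ is hyperbolic, then
\[\Cdim\p G_\phi=2.\]
Moreover, $G_\phi$ has a quasiconvex subgroup whose boundary is a Menger curve of conformal dimension two. In particular, $\p G_\phi$ contains $K_{3,3}$ and every other finite graph.
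\end{Mainthm}

The new content is the upper bound. The Menger curve is located by combining the dimension formula with \cite{KK00,LT17,CM22}; unlike the graphs of \cite{AHS21}, it is not explicit. The upper bound follows from the vanishing of the second $L^2$-Betti number of $G_\phi$ and the next theorem, in which $\ell^p\oH^2$ denotes reduced $\ell^p$-cohomology.

\begin{thm}\label{thm:formula}
Let $G$ be a non-elementary hyperbolic group with $\cd_\Q G\leq 2$, and let $1<p<\infty$. Then $\ell^p\oH^2(G)\neq 0$ if $p<\Cdim\p G$, and $\ell^p\oH^2(G)=0$ if $p>\Cdim\p G$.
\end{thm}

The vanishing statement is due to Bourdon \cite{Bou16}. The non-vanishing statement was proved for Fuchsian buildings by L\'opez Neumann \cite{Lop22}, using the explicit value of their conformal dimension.

We prove non-vanishing as follows. If $p<\Cdim\p G$, then the theory of combinatorial modulus provides a well-spread random arc in $\p G$. Coning it off gives a random $2$-chain with small expected coefficients (Proposition~\ref{prop:random}). This chain is not a cycle, and in a general metric space a large family of arcs need not close up into loops: consider the product of a Cantor set and an interval. So we use the group structure, and argue by contradiction. We mark some cells of the random chain, and we assign to each {\it marking} a cost, which the smallness of the coefficients bounds from below. The regularity of a marking is measured by a maximal inequality on $G$. An irregular marking can be made cheaper by pushing it towards the boundary (Lemma~\ref{lem:refine}). If $\ell^p\oH^2(G)=0$, then a regular marking can be made cheaper by moving it along a cocycle of small norm (Lemma~\ref{lem:jump}). Repeating these two moves violates the lower bound on the cost.

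The Main Theorem extends the analogy between free groups and surfaces. The mapping torus of a pseudo-Anosov homeomorphism of a closed surface has the round $2$-sphere as its boundary, so it too has conformal dimension two. The value two is also a metric form of non-planarity. Indeed, hyperbolic groups $F_n\rtimes\Z$ are {\it cubulated} \cite{HW15}, meaning that they act properly and cocompactly on CAT(0) cube complexes. By Ha\"issinsky \cite{Hai15}, a cubulated hyperbolic group with planar boundary other than the sphere is virtually a convex cocompact Kleinian group, and so has conformal dimension less than two.

It follows that conformal dimension cannot separate the quasi-isometry classes of the groups $G_\phi$. Whether it is attained does separate some of them; see Proposition~\ref{prop:attain}.

Our methods apply beyond mapping tori, and at the exponent two they give a converse.

\begin{thm}\label{thm:betti}
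Let $G$ be a non-elementary hyperbolic group with $\cd_\Q G\leq 2$. If $b_2^{(2)}(G)=0$, then $\Cdim\p G\leq 2$. If $G$ is cubulated and $b_2^{(2)}(G)>0$, then $\Cdim\p G>2$.
\end{thm}

For example, every non-elementary hyperbolic one-relator group has conformal dimension at most two, since it satisfies $\cd_\Q G\leq2$ and $b_2^{(2)}(G)=0$ \cite{DL07}. In the next statement, the free kernel is allowed to have infinite rank.

\begin{cor}\label{cor:char}
A non-elementary cubulated hyperbolic group $G$ is virtually free-by-cyclic if and only if $\dim\p G\leq 1$ and $\Cdim\p G\leq 2$.
\end{cor}

Kielak--Linton \cite[Corollary 1.7]{KL24} proved the ``if'' direction under the strict inequality $\Cdim\p G<2$, and they left open the possibility of a converse.

\section{Preliminaries}\label{sec:prelims}

\subsection{Conformal dimension and combinatorial modulus}

\begin{defn}
A compact metric space is {\it Ahlfors $D$-regular} if it carries a measure for which every ball of radius $r$, with $r$ at most the diameter, has mass comparable to $r^D$. For a non-elementary hyperbolic group $G$, the {\it conformal dimension} $\Cdim\p G$ is the infimum of those $D$ for which $\p G$ has an Ahlfors $D$-regular metric quasisymmetric to a visual metric. It is {\it attained} if the infimum is a minimum.
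\end{defn}

\begin{notation}
Until the end of Section~\ref{sec:two}, $G$ is a non-elementary hyperbolic group with $\cd_\Q G\leq 2$. We write $Z=\p G$ and $Q=\Cdim Z$. We let $d$ be an Ahlfors $D$-regular metric on $Z$ of diameter one that is quasisymmetric to a visual metric; thus $D\geq Q$. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $G$, on $d$, on the choices made in this section, and on the exponents in use. Further dependence is shown by subscripts. The exponent conjugate to $p$ is $p'$.
\end{notation}

\begin{defn}
Fix maximal $2^{-k}$-separated sets $V_k\subset Z$ with $V_0\subset V_1\subset\cdots$, and fix a large constant $\lambda$. For $x\in Z$ and integers $j,N\geq 0$, let $\Gamma(x,j,N)$ be the set of sequences $\gamma=(z_0,\dots,z_l)$ of distinct points of $V_{j+N}$ such that $d(z_{i-1},z_i)\leq\lambda 2^{-j-N}$ for all $i$, $d(z_0,x)\leq 2^{-j}$, and $z_l$ is the first term at distance at least $2^{1-j}$ from $x$. We call these sequences {\it strings}. A function $\omega\colon V_{j+N}\to[0,\infty)$ is {\it admissible} if $\sum_{z\in\gamma}\omega(z)\geq 1$ for all $\gamma\in\Gamma(x,j,N)$. Set
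\[\Mod_p\Gamma(x,j,N)=\min_{\omega\text{ admissible}}\|\omega\|_p^p,\qquad M_p(N)=\sup_{x,j}\Mod_p\Gamma(x,j,N).\]
\end{defn}

The number $M_p(N)$ is finite, because a string has at most $C2^{ND}$ possible initial points. The next theorem is one half of the description of conformal dimension as a critical exponent, due to Carrasco Piaggio and to Keith--Kleiner (unpublished).

\begin{thm}\cite{Car13}\label{thm:carrasco}
If $1<p<Q$, then $M_p(N)$ does not tend to zero as $N\to\infty$. \qed
\end{thm}

\begin{thm}\cite{BP03}\label{thm:BP}
If $p>\max\{1,Q\}$, then $\ell^p\oH^1(G)\neq0$. In particular, if $b_1^{(2)}(G)=0$, then $Q\geq 2$. \qed
\end{thm}

\subsection{Coordinates on the group}

Let $X$ be the Cayley $2$-complex of a finite presentation of $G$. For $u,v\in G$, choose a geodesic edge path $[u,v]$ from $u$ to $v$, which we also regard as a $1$-chain. The word length of $u$ is $|u|$.

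By Bonk--Schramm \cite[Sections 7 and 8]{BS00}, the group $G$ is quasi-isometric to the hyperbolic cone over $(Z,d)$. So every $u\in G$ has a {\it center} $\zeta(u)\in Z$ and an integer {\it level} $\ell(u)\geq0$, with the following two properties. Put
\[\vr(u)=2^{-\ell(u)},\qquad \delta(u,v)=d(\zeta(u),\zeta(v))+\vr(u)+\vr(v).\]
First, for all $z\in Z$ and $j\geq0$ there is $\iota(z,j)\in G$ whose level is within $C$ of $j$ and whose center is within $C2^{-j}$ of $z$. Second, the distance from $x\in G$ to any geodesic between $u$ and $v$ agrees, up to additive and multiplicative constants, with
\begin{equation}\label{eq:gromov}
\log\frac{\delta(u,x)\,\delta(x,v)}{\vr(x)\,\delta(u,v)}.
\end{equation}
Indeed, \eqref{eq:gromov} is the Gromov product in the cone up to a bounded error, and quasi-isometries coarsely preserve Gromov products. Note that $\delta$ satisfies the triangle inequality.

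\begin{lemma}\label{lem:coords}
Let $u,v,x\in G$ and $R,a\geq1$.
\begin{enumerate}
\item If $|u^{-1}v|\leq R$, then $\delta(u,v)\leq C_R\min\{\vr(u),\vr(v)\}$, and so $|\ell(u)-\ell(v)|\leq C_R$. If $\delta(u,v)\leq 2^a\min\{\vr(u),\vr(v)\}$, then $|u^{-1}v|\leq Ca$.
\item If $x$ is within $R$ of $[u,v]$, then $\min\{\delta(x,u),\delta(x,v)\}\leq C_R\vr(x)$ and $\vr(x)\leq C_R\delta(u,v)$. If $x$ is within $R$ of $[1,v]$, then $\delta(x,v)\leq C_R\vr(x)$.
\item If $\delta(x,u)\leq R\vr(x)$ and $\vr(x)\leq R\delta(u,v)$, then $x$ is within $C_R$ of every geodesic between $u$ and $v$.
\item At most $CR^D$ elements of level $j$ have their centers in a given ball of radius $R2^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is the degenerate case of \eqref{eq:gromov}, in which the geodesic is a point. For (2), apply \eqref{eq:gromov} with the inequalities $\delta(u,v)\leq2\max\{\delta(x,u),\delta(x,v)\}$, $\delta(x,\cdot)\geq\vr(x)$, and $\vr(1)\leq\delta(1,\cdot)\leq3$. In (3), we have $\delta(x,v)\leq(R^2+1)\delta(u,v)$, so \eqref{eq:gromov} is bounded. For (4), cover the ball by $CR^D$ balls of radius $2^{-j}$ and use (1).
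\end{proof}

\subsection{Fillings and $\ell^p$-cohomology}

Since $\cd_\Q G\leq 2$, the $\Q G$-module $Z_1(X;\Q)$ of $1$-cycles is projective. Fix an equivariant section $\sigma\colon Z_1(X;\Q)\to C_2(X;\Q)$ of $\p$, and let $\pi=\sigma\p$. The idempotent $\pi$ is given by a finite matrix over $\Q G$, so it acts on real $2$-chains of arbitrary support. A $2$-chain $W$ is {\it normal} if $\pi W=W$. If $X$ is contractible, then every $2$-chain is normal.

Each $2$-cell is {\it based} at one of its vertices, equivariantly. Let $n_\pi$ be a common denominator of the coefficients of $\pi$. For a $2$-chain $W$ and $g\in G$, put
\[|W|(g)=n_\pi\sum_{\tau\text{ based at }g}|W(\tau)|.\]
If $z$ is an integral $1$-cycle, then $\sigma(z)$ is normal and $|\sigma(z)|$ takes integer values.

The complex $0\to\pi C_2\to C_1\to C_0$ is a projective resolution of $\Q$. Write $\p^*$ and $\pi^*$ for the adjoints of $\p$ and $\pi$. Then $\ell^p\oH^2(G)$ is the quotient of $\pi^*\ell^pC^2(X)$ by the closure of $\p^*\ell^pC^1(X)$. By the Hahn--Banach theorem, it is non-zero if and only if there is a non-zero normal $2$-cycle in $\ell^{p'}$. The von Neumann dimension of the space of normal $2$-cycles in $\ell^2$ is $b_2^{(2)}(G)$; see \cite{Luc02}.

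\begin{lemma}\label{lem:kernel}
Suppose that $\ell^p\oH^2(G)=0$, and let $\eta>0$. There exist $R$ and a finitely supported $\kappa\colon G\to[0,\infty)$ with $\|\kappa\|_p\leq\eta$ such that
\[|W|(g)\leq\sum_{h\in G}\kappa(h)\,|W|(gh)\]
whenever $W$ is normal and $\p W$ vanishes within distance $R$ of $g$.
\end{lemma}

\begin{proof}
For each $2$-cell $\tau$ based at $1$, there is a finitely supported $1$-cochain $\xi_\tau$ for which the finitely supported cochain $\kappa_\tau=\pi^*\tau-\p^*\xi_\tau$ has $\ell^p$-norm as small as we like. If $W$ is normal, then $W(g\tau)=\la g\kappa_\tau,W\ra+\la g\xi_\tau,\p W\ra$. Let $\kappa(h)$ be the sum of $|\kappa_\tau(\tau')|$ over all $\tau$ based at $1$ and all $\tau'$ based at $h$.
\end{proof}

\section{Slices}\label{sec:slices}

In this section, we show that a coefficient of a normal cycle is controlled by the coefficients on each of many thin sets at a deeper level. For a $2$-cell $\tau$ and $u,v\in G$, let $\beta_\tau(u,v)$ be the coefficient of $\tau$ in $\sigma([1,u]+[u,v]-[1,v])$.

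\begin{lemma}\label{lem:cocycle}
There is $K\geq1$ such that the following hold for every $2$-cell $\tau$, with base vertex $g$.
\begin{enumerate}
\item $|\beta_\tau(u,v)|\leq K$ for all $u,v$.
\item $\beta_\tau(u,v)=0$ unless $\min\{\delta(u,g),\delta(v,g)\}\leq K\vr(g)$.
\item $\beta_\tau(u,v)+\beta_\tau(v,w)=\beta_\tau(u,w)$ if $\delta(u,v),\delta(v,w),\delta(u,w)\leq\vr(g)/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic triangle is thin, so it is a sum of loops of bounded length, each of which meets the triangle and only boundedly many of which pass through any one vertex. There are finitely many orbits of such loops. Thus the image of the triangle under $\sigma$ has bounded coefficients and is supported within a bounded distance of its sides. This gives (1), and with Lemma~\ref{lem:coords}(2) it gives (2). The difference of the two sides in (3) is the coefficient of $\tau$ in $\sigma([u,v]+[v,w]-[u,w])$. It vanishes for $K$ large, again by Lemma~\ref{lem:coords}(2).
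\end{proof}

\begin{lemma}\label{lem:slices}
For every sufficiently large integer $A$ and every $g\in G$, there are between $c2^A$ and $C2^A$ subsets $\Pi_t(g)$ of
\[U(g)=\{y\in G : |\ell(y)-\ell(g)-A|\leq C,\ \delta(y,g)\leq C\vr(g)\},\]
called {\it slices}, with the following properties. Let $\eps=2^{-A}\vr(g)$.
\begin{enumerate}
\item For $R\geq1$, at most $CR$ slices contain an element whose center lies in a given ball of radius $R\eps$.
\item If $W$ is normal and $\p W$ vanishes within distance $CA$ of $g$, then for every $t$,
\[|W|(g)\leq C\sum_{y\in\Pi_t(g)}|W|(y).\]
\end{enumerate}
The constants do not depend on $A$.
\end{lemma}

\begin{proof}
Let $j=\ell(g)+A$ and $r=\vr(g)/(10K)$. Choose a maximal $r$-separated set $Y\subset Z$ and order it. For each integer $t$ with $r\leq t\eps\leq2r$, define
\[\Pi_t(g)=\{y\in U(g) : |d(\zeta(y),z)-t\eps|\leq C\eps\text{ for some }z\in Y\}.\]
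Only boundedly many $z\in Y$ can occur here, so (1) follows from the triangle inequality.

To prove (2), fix $t$ and a cell $\tau$ based at $g$, and write $\beta=\beta_\tau$. For $u\in G$, let $\theta u=\iota(z,j)$, where $z$ is the first point of $Y$ within $t\eps$ of $\zeta(u)$. Orient the edges of $X$, and call an edge {\it deep} if its initial vertex has level at least $j$. For an edge $e$ from $u$ to $v$, define
\[\xi_0(e)=\sigma([1,u]+e-[1,v])(\tau),\qquad \xi(e)=\begin{cases}\beta(\theta u,\theta v)&\text{if $e$ is deep,}\\0&\text{otherwise.}\end{cases}\]
Then $\p^*\xi_0=\pi^*\tau$, and $\xi_0(e)=\beta(u,v)$ unless $e$ is within a bounded distance of $g$. Let $\psi(u)=\beta(u,\theta u)$ if $u$ lies on a deep edge, and let $\psi(u)=0$ otherwise.

If $e$ is deep, then the values of $\delta$ on $\{u,v,\theta u,\theta v\}$ are at most $4r+C\eps\leq\vr(g)/K$. Lemma~\ref{lem:cocycle}(3) then gives $\xi(e)=\xi_0(e)+\psi(v)-\psi(u)$. So the cochain $\xi'=\xi_0+\p^*\psi-\xi$ vanishes on deep edges. By Lemma~\ref{lem:cocycle}(2), both $\xi$ and $\xi'$ vanish on $e$ unless $\delta(u,g)\leq C\vr(g)$. By Lemma~\ref{lem:coords}(1), $\xi'$ is supported within distance $CA$ of $g$. Since $\pi^*\tau=\p^*\xi+\p^*\xi'$, we obtain $W(\tau)=\la\p^*\xi,W\ra$.

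The cochain $\p^*\xi$ is bounded, and it remains to locate its support. It vanishes on cells with no deep edge. On a cell all of whose edges are deep, it equals $\pi^*\tau$, which is zero there because $A$ is large. Hence any cell in its support is based at some $y\in U(g)$. The map $\theta$ is not constant on the vertices of this cell, because $\beta(w,w)=0$. So some $z\in Y$ is within $t\eps$ of the center of one vertex but not of another. These centers are within $C\eps$ of $\zeta(y)$, and therefore $y\in\Pi_t(g)$.
\end{proof}

We recover the vanishing half of Theorem~\ref{thm:formula}.

\begin{cor}\cite{Bou16}\label{cor:vanish}
If $p>\max\{1,Q\}$, then $\ell^p\oH^2(G)=0$.
\end{cor}

\begin{proof}
Choose $d$ with $D<p$, and let $W$ be a normal $2$-cycle in $\ell^{p'}$. Each element lies in boundedly many slices of $g$, and $\#U(g)\leq C2^{AD}$. Averaging Lemma~\ref{lem:slices}(2) over $t$ and applying H\"older's inequality gives $|W|(g)\leq C2^{A(D/p-1)}\|W\|_{p'}$. Now let $A\to\infty$.
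\end{proof}

\section{A random $2$-chain}\label{sec:random}

\begin{construction}
For a string $\gamma=(z_0,\dots,z_l)\in\Gamma(x_0,j_0,N)$, let $u_i=\iota(z_i,j_0+N)$ and
\[W_\gamma=\sigma\big([1,u_0]+[u_0,u_1]+\dots+[u_{l-1},u_l]-[1,u_l]\big).\]
This chain is normal, $|W_\gamma|$ takes integer values, and $W_\gamma(\tau)=\sum_i\beta_\tau(u_{i-1},u_i)$.
\end{construction}

\begin{lemma}\label{lem:support}
Let $\gamma\in\Gamma(x_0,j_0,N)$.
\begin{enumerate}
\item If $j\leq j_0+N-C_R$, then $\p W_\gamma$ vanishes within distance $R$ of $g$ for all but at most $C_R$ elements $g$ of level $j$.
\item If $C\leq N_0\leq N-C$, then $|W_\gamma|$ is non-zero on at least $c2^{N_0}$ elements of the set
\[\{y\in G : |\ell(y)-j_0-N_0|\leq C,\ d(\zeta(y),x_0)\leq2^{1-j_0}\}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The paths $[u_{i-1},u_i]$ lie at levels at least $j_0+N-C$. So in (1), only elements within $R$ of $[1,u_0]\cup[1,u_l]$ can be exceptional. These are counted by Lemma~\ref{lem:coords}(2) and (4).

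For (2), let $j_1=j_0+N_0$ and $C2^{-j_1}\leq r\leq2^{-j_0-1}$. Let $f$ be the indicator function of $\{u: d(\zeta(u),z_0)>r\}$. Let $\xi=\p^*f$ on edges whose initial vertex has level at least $j_1$, and let $\xi=0$ on the other edges. By Lemma~\ref{lem:coords}(2), $\xi$ vanishes along $[1,u_0]$ and $[1,u_l]$. Hence
\[\la\p^*\xi,W_\gamma\ra=f(u_l)-f(u_0)=1.\]
A cell in the support of $\p^*\xi$ is based at an element $y$ with $|\ell(y)-j_1|\leq C$ and $|d(\zeta(y),z_0)-r|\leq C2^{-j_1}$. Letting $r$ vary produces $c2^{N_0}$ distinct such elements with $|W_\gamma|(y)\neq0$.
\end{proof}

\begin{prop}\label{prop:random}
Let $1<p<Q$. For arbitrarily large $N$, there exist $x_0$, $j_0$, and a probability measure on $\Gamma(x_0,j_0,N)$ such that
\[\sum_{\ell(g)=j}\big(\E\,|W_\gamma|(g)\big)^{p'}\leq C\qquad\text{for all }j\leq j_0+N-C.\]
The constant does not depend on $N$.
\end{prop}

\begin{proof}
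There are arbitrarily large $N$ with $M_p(N)\geq c\max\{1,M_p(0),\dots,M_p(N)\}$. This follows from Theorem~\ref{thm:carrasco} if $M_p$ is bounded, and by taking record values if it is not. Fix such an $N$. Choose $\Gamma=\Gamma(x_0,j_0,N)$ with $\Mod_p\Gamma\geq M_p(N)/2$, and let $k=j_0+N$. By the minimax theorem,
\[(\Mod_p\Gamma)^{-1/p}=\max_{\omega\geq0,\ \|\omega\|_p\leq1}\ \min_{\gamma\in\Gamma}\ \sum_{z\in\gamma}\omega(z)=\min_\mu\|P_\mu\|_{p'},\]
where $\mu$ ranges over probability measures on $\Gamma$ and $P_\mu(z)=\mu\{\gamma: z\in\gamma\}$. Let $\mu$ be a minimizer.

Let $g$ have level $j\leq k-C$, and let $j'=j+\lceil\log_2(15K)\rceil$. Consider a block of consecutive terms of $\gamma$ of diameter at most $14\cdot2^{-j'}$. By Lemma~\ref{lem:cocycle}(3), its contribution to $W_\gamma(\tau)$ telescopes for every $\tau$ based at $g$. The contribution is therefore bounded, and it is zero unless the block lies in the ball $B_g=B(\zeta(g),C\vr(g))$.

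If $j'\leq j_0+1$, then all of $\gamma$ is one such block. Hence $|W_\gamma|(g)\leq C$, and $|W_\gamma|(g)=0$ unless $d(\zeta(g),x_0)\leq C\vr(g)$. The estimate follows from Lemma~\ref{lem:coords}(4).

Suppose that $j'\geq j_0+2$. Cut $\gamma$ into consecutive blocks, each of which ends at the first term at distance at least $3\cdot2^{-j'}$ from its start, and attach any remainder to the last block. There is at least one block, and each has diameter at most $14\cdot2^{-j'}$. Each block begins with a string in $\Gamma(x,j',k-j')$ for some $x\in V_{j'}$. Only boundedly many $x$ arise from blocks in $B_g$. Let $\omega_g$ be the sum of optimal admissible functions for these $x$. Since $k-j'\leq N$, we have $\|\omega_g\|_p\leq CM_p(N)^{1/p}$. Every term of $\gamma$ lies in at most two blocks, so
\[|W_\gamma|(g)\leq C\sum_{z\in\gamma\cap B_g}\omega_g(z),\qquad\text{and}\qquad\E\,|W_\gamma|(g)\leq CM_p(N)^{1/p}\,\|P_\mu1_{B_g}\|_{p'}.\]
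The balls $B_g$ with $\ell(g)=j$ have bounded overlap, and $\|P_\mu\|_{p'}\leq CM_p(N)^{-1/p}$. Summing $p'$-th powers completes the proof.
\end{proof}

\section{Markings}\label{sec:markings}

\begin{notation}
Throughout this section, $1<p<Q$, and we assume for a contradiction that $\ell^p\oH^2(G)=0$. Set
\[\alpha=\frac{Q-p}{6pQ},\qquad p_1=Q-\frac\alpha5,\]
and choose the metric $d$ so that $D<Q+\alpha/5$. Then
\begin{equation}\label{eq:exponents}
D-p_1-\frac\alpha2<-\frac{\alpha}{10},\qquad p_1-p-3pQ\alpha>\frac{Q-p}{3}.
\end{equation}
We write $\|\cdot\|$ for the norm of $\ell^Q(G)$. We let $\gamma$ range over a set $\Gamma(x_0,j_0,N)$ equipped with a probability measure. No constant will depend on this set or on the measure.
\end{notation}

\begin{defn}\label{def:marking}
Let $m\geq1$ be a power of two, let $\Sigma>0$, and let $\Lambda\geq1$. A {\it marking of type $(m,\Sigma,\Lambda)$} is a family of finite sets $S_\gamma\subset G$ with the following properties.
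\begin{enumerate}
\item[(M1)] $|W_\gamma|(g)\geq m$ for all $g\in S_\gamma$.
\item[(M2)] The union $S=\bigcup_\gamma S_\gamma$ has at most $\Sigma$ elements.
\item[(M3)] For every $f\colon G\to[0,\infty)$, the maximal function
\[\cM f(v)=\max_\gamma\sum_{g\in S_\gamma}f(g^{-1}v)\]
satisfies $\|\cM f\|^Q\leq\Lambda\Sigma\|f\|^Q$.
\end{enumerate}
The {\it mass} of the marking is $\nu=\E\,\#S_\gamma$, which we require to be positive. Its {\it cost} is
\[\cost=\frac{\Sigma\,(m^Q\Lambda)^\alpha}{(m\nu)^{p_1}}.\]
The marking is {\it $R$-interior} if $\p W_\gamma$ vanishes within distance $R$ of $S_\gamma$ for every $\gamma$.
\end{defn}

The type is part of the data, and it is unaffected by shrinking the sets $S_\gamma$. The parameter $\Lambda$ measures irregularity. When we construct a second marking, we denote its data by primes.

\subsection{Refining an irregular marking}

\begin{lemma}\label{lem:refine}
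There exist $A$ and $R$ with the following property. For every $R$-interior marking with $\Lambda\geq2^A$, there is a marking contained in its $R$-neighborhood such that
\[\cost'\leq2^{-p_1-1}\cost,\qquad\nu'\Lambda'\geq4\nu\Lambda,\qquad\nu'\geq4\nu.\]
\end{lemma}

\begin{proof}
We use the slices of Lemma~\ref{lem:slices}, with $R=CA$. The integer $A$ is chosen at the end, and the constants do not depend on it. The new marks will lie on slices of the old ones.

\smallskip
{\it Step 1: discarding slices.} Marks at different levels may lie on top of one another, and we first limit this by a heavy-child argument. Assign to each point of $V_{j+1}$ a parent in $V_j$ within distance $2^{-j}$, and to each point of $Z$ a branch of the resulting tree that converges to it. This gives nested partitions of $Z$ into {\it cubes}, which we regard as nodes of the tree. A cube of generation $j$ has diameter at most $C2^{-j}$, and a ball of radius $2^{-j}$ meets boundedly many such cubes.

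Say that a cube is {\it adjacent} to $g$ if it has generation $\ell(g)$ and comes within distance $\vr(g)$ of $\zeta(U(g))$. Each $g$ is adjacent to boundedly many cubes, and conversely. Let $\cI$ be the set of cubes adjacent to an element of $S$, so that $\#\cI\leq C\Sigma$. For a cube $J$, let $\wt(J)$ be the number of its descendants in $\cI$, counting $J$ itself. Fix an integer $s\geq1$. For each $I\in\cI$, consider the descendants $s$ generations below $I$. Call one of them with maximal weight {\it heavy}, and call the others {\it light}.

For $g\in S$, discard every slice containing an element whose center is within $2^{-s}\vr(g)$ of the heavy descendant of a cube adjacent to $g$. By Lemma~\ref{lem:slices}(1), at most $C2^{A-s}$ slices are discarded, where $C$ does not depend on $s$. Fix $s$, independently of $A$, so that at least $c2^A$ slices remain. From now on constants may depend on $s$.

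We claim that if functions $\varphi_J$ on $G$ are supported in $\zeta^{-1}(J)$, where $J$ ranges over the light cubes, then
\begin{equation}\label{eq:light}
\Big\|\sum_J\varphi_J\Big\|^Q\leq C\Sigma\max_J\|\varphi_J\|^Q.
\end{equation}
Suppose that a light cube $J'$ lies at least $s$ generations below a cube $J$. Then $\wt(J)$ counts the member of $\cI$ that is $s$ generations above $J'$, as well as everything counted by $J'$ and by the corresponding heavy cube. So $\wt(J)+1\geq2(\wt(J')+1)$. For $i\geq0$, let $\cL_i$ be the set of light cubes with $2^i\leq\wt+1<2^{i+1}$. It follows that a branch of the tree contains at most $s$ members of $\cL_i$. Hence $(2^i-1)\#\cL_i\leq s\,\#\cI$. Since also $\#\cL_0\leq C\Sigma$, we have $\#\cL_i\leq C2^{-i}\Sigma$ for all $i$. The sum over $\cL_i$ thus has norm at most $s(C2^{-i}\Sigma)^{1/Q}\max_J\|\varphi_J\|$. Summing over $i$ proves \eqref{eq:light}.

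\smallskip
{\it Step 2: the new marks.} Let $g\in S_\gamma$, and let $\Pi_t(g)$ be a remaining slice. By Lemma~\ref{lem:slices}(2), the integers $|W_\gamma|(y)$ with $y\in\Pi_t(g)$ sum to at least $cm$. Sort them by dyadic size. We find an integer $b$ with $0\leq b\leq\log_2m$ such that $|W_\gamma|\geq2^{-b}m$ on at least $c2^b/(b+1)^2$ elements of the slice. Select at least $c2^b/(b+1)^2$ and at most $2^b$ of these elements.

For some value of $b$, which we now fix, the expected number of pairs $(g,t)$ giving that value is at least $c2^A\nu/(b+1)^2$. Let $F_{\gamma,g}\subset U(g)$ be the union of the selections made in those slices of $g$ that gave this value. Define
\[S'_\gamma=\bigcup_{g\in S_\gamma}F_{\gamma,g},\qquad m'=2^{-b}m,\qquad\Sigma'=C2^{AD}\Sigma.\]
Conditions (M1) and (M2) hold. An element of $G$ lies in $U(g)$ for boundedly many $g$, and in boundedly many slices of each. Therefore
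\begin{equation}\label{eq:mass}
\nu'\geq c\,2^{A+b}\nu/(b+1)^4.
\end{equation}
Moreover, $\#F_{\gamma,g}\leq C2^{A+b}$. By Lemma~\ref{lem:slices}(1), for $a\geq0$ at most $C2^{a+b}$ elements of $F_{\gamma,g}$ have their centers in a given ball of radius $2^{a-A}\vr(g)$.

\smallskip
{\it Step 3: the maximal inequality.} We have
\[\cM'f(v)\leq\max_\gamma\sum_{g\in S_\gamma}\ \sum_{y\in F_{\gamma,g}}f(y^{-1}v).\]
Call a term {\it long} if $\delta(y,v)>2^{-s}\vr(g)$, and {\it short} otherwise. In both cases we count the ways of cutting a geodesic word in two, as in the proof of Haagerup's inequality \cite{Haa79}.

For a long term, $g$ is within $C$ of every geodesic between $y$ and $v$, by Lemma~\ref{lem:coords}(3). Write $w=y^{-1}g$ and $h=g^{-1}v$. Then $|w|\leq CA$, and $w$ is within $C$ of $[1,wh]$. For any $h\in G$, define $\tilde f(h)^Q=\sum_wf(wh)^Q$, where the sum is over all $w$ with these two properties. A given element of $G$ has at most $CA$ such factorizations $wh$, so $\|\tilde f\|^Q\leq CA\|f\|^Q$. By H\"older's inequality, the long terms belonging to $g$ sum to at most $(C2^{A+b})^{1-1/Q}\tilde f(g^{-1}v)$. So the long part of $\cM'f$ is at most $(C2^{A+b})^{1-1/Q}\cM\tilde f$. By (M3), the $Q$-th power of its norm is at most
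\begin{equation}\label{eq:long}
CA\,2^{(A+b)(Q-1)}\Lambda\Sigma\|f\|^Q.
\end{equation}

For the short terms, fix $g\in S$ and let $\eps=2^{-A}\vr(g)$. Let $\varphi_g(v)$ be the maximum over $\gamma$ of the sum of the short terms belonging to $g$. For $y\in U(g)$, let the {\it height} of $(y,v)$ be the least integer $a\geq0$ with $\delta(y,v)\leq2^a\eps$. Short terms have $a\leq A$. Define $\varphi_{g,a}$ like $\varphi_g$, using only the terms of height $a$. For given $\gamma$ and $v$ there are at most $C2^{a+b}$ such terms, so
\[\|\varphi_{g,a}\|^Q\leq C2^{(a+b)(Q-1)}\sum_{h\in G}f(h)^Q\ \#\{y\in U(g):(y,yh)\text{ has height }a\}.\]
Suppose that $(y,yh)$ has height $a$, and let $x=\iota(\zeta(y),\ell(g)+A-a)$. The numbers $\vr(x)$, $\delta(x,y)$ and $\delta(y,yh)$ are all comparable to $2^a\eps$. By Lemma~\ref{lem:coords}(1) and (3), the element $y^{-1}x$ has length at most $C(a+1)$ and is within $C$ of $[1,h]$. For fixed $h$, this leaves at most $C(a+1)$ possibilities for $y^{-1}x$. By Lemma~\ref{lem:coords}(4), there are at most $C2^{(A-a)D}$ possibilities for $x$. These two elements determine $y$. Since $D\geq Q$, we obtain
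\[\|\varphi_{g,a}\|^Q\leq C(a+1)2^{-a}\,2^{AD+b(Q-1)}\|f\|^Q.\]
Summing the norms over $a$ gives $\|\varphi_g\|^Q\leq C2^{AD+b(Q-1)}\|f\|^Q$.

By the choice of slices in Step 1, if $\varphi_g(v)\neq0$, then $\zeta(v)$ lies in a light descendant of a cube adjacent to $g$. Restrict $\varphi_g$ to each of these light cubes. Each light cube arises from boundedly many $g$, so \eqref{eq:light} gives
\begin{equation}\label{eq:short}
\Big\|\sum_{g\in S}\varphi_g\Big\|^Q\leq C2^{AD+b(Q-1)}\Sigma\|f\|^Q.
\end{equation}

\smallskip
{\it Step 4: the cost.} By \eqref{eq:long} and \eqref{eq:short},
\[\|\cM'f\|^Q\leq C2^{b(Q-1)}\big(1+A2^{-A}\Lambda\big)\Sigma'\|f\|^Q.\]
Since $\Lambda\geq2^A$, condition (M3) holds with $\Lambda'=2^{b(Q-1)-A/2}\Lambda\geq1$ once $A$ is large. Then $(m')^Q\Lambda'=2^{-b-A/2}m^Q\Lambda$. By \eqref{eq:mass} and \eqref{eq:exponents},
\[\frac{\cost'}{\cost}\leq C\,2^{A(D-p_1-\alpha/2)}\,2^{-\alpha b}(b+1)^{4p_1}\leq C2^{-\alpha A/10}.\]
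Also, $\nu'\geq c2^A\nu$ and $\nu'\Lambda'\geq c2^{A/2}\nu\Lambda$. All three conclusions hold for large $A$.
\end{proof}

\subsection{Moving a regular marking}

We now fix $A$ as in Lemma~\ref{lem:refine}. The next lemma is the only place where we use the assumption $\ell^p\oH^2(G)=0$.

\begin{lemma}\label{lem:jump}
There exist $R$ and $C_1\geq1$ with the following property. For every $R$-interior marking with $\Lambda<2^A$, there is a marking contained in its $R$-neighborhood such that
\[\cost'\leq2^{-p_1-1}\cost,\qquad\nu'\Lambda'\geq4\nu\Lambda,\qquad\nu'\geq\nu/C_1.\]
\end{lemma}

\begin{proof}
Let $k_0$ be a large integer, chosen at the end; the constants $c$ and $C$ do not depend on it. Take $\kappa$ and $R$ from Lemma~\ref{lem:kernel} with $\eta=2^{-k_0}$, and enlarge $R$ so that $\kappa$ is supported within distance $R$ of $1$. Let
\[E_k=\{h\in G : 2^{-k-1}<\kappa(h)\leq2^{-k}\}.\]
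Then $\#E_k\leq2^{pk}$, and $E_k$ is empty unless $k_0\leq k\leq k_1$, where $k_1$ depends on $\kappa$. For $g\in S_\gamma$,
\begin{equation}\label{eq:trunc}
m\leq\sum_k2^{-k}\sum_{h\in E_k}\min\{|W_\gamma|(gh),\,2^km\}.
\end{equation}
Indeed, if some minimum equals $2^km$, then that term alone suffices, and otherwise \eqref{eq:trunc} follows from Lemma~\ref{lem:kernel}.

Let $n_{\gamma,k}(y)=\#\{g\in S_\gamma: g^{-1}y\in E_k\}$. For integers $i,b\geq0$ with $2^{k-b}m\geq1$, let
\[S^{k,i,b}_\gamma=\{y\in G : n_{\gamma,k}(y)\geq2^i,\ |W_\gamma|(y)\geq2^{k-b}m\}.\]
Sum \eqref{eq:trunc} over $g\in S_\gamma$. Then sort the elements $y=gh$ by the dyadic sizes of $n_{\gamma,k}(y)$ and of the minimum. This gives
\[m\nu\leq4\sum_{k,i,b}2^{i-k}\cdot2^{k-b}m\cdot\E\,\#S^{k,i,b}_\gamma.\]
So for some triple $(k,i,b)$, the sets $S'_\gamma=S_\gamma^{k,i,b}$ and the number $m'=2^{k-b}m$ satisfy
\begin{equation}\label{eq:jumpmass}
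m'\nu'\geq\frac{c\,2^{k-i}\,m\nu}{k^2(i+1)^2(b+1)^2}.
\end{equation}
Here $2^i\leq\#E_k\leq2^{pk}$, since the sets $S'_\gamma$ are not all empty.

We have $\cM1_{E_k}\geq2^i$ on $\bigcup_\gamma S'_\gamma$. By (M3) for the old marking, (M2) holds with
\[\Sigma'=2^{pk-iQ}\Lambda\Sigma.\]
Next, $\cM'f\leq\cM\tilde f$, where $\tilde f(v)=\sum_{h\in E_k}f(h^{-1}v)$. Since $\|\tilde f\|\leq2^{pk}\|f\|$,
\[\|\cM'f\|^Q\leq2^{pkQ}\Lambda\Sigma\|f\|^Q\leq2^{2pQk}\Sigma'\|f\|^Q.\]
So (M3) holds with $\Lambda'=2^{2pQk}$.

Using \eqref{eq:jumpmass}, the inequalities $1\leq\Lambda<2^A$ and $p_1<Q$, and \eqref{eq:exponents}, we obtain
\begin{align*}
\frac{\cost'}{\cost}&\leq C\,2^{A+pk-iQ}\cdot2^{\alpha Q(k-b+2pk)}\cdot2^{(i-k)p_1}\big(k(i+1)(b+1)\big)^{2p_1}\\
&\leq C\,2^Ak^{4p_1}2^{-k(Q-p)/3}.
\end{align*}
Inequality \eqref{eq:jumpmass} also gives $\nu'\geq c2^{-pk}k^{-4}\nu$, and hence $\nu'\Lambda'\geq c2^{pk-A}k^{-4}\nu\Lambda$. Since $k\geq k_0$, the first two conclusions hold when $k_0$ is large. The third holds because $k\leq k_1$.
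\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}

By Corollary~\ref{cor:vanish}, it remains to derive a contradiction from the assumption of this section. Let $R$ be large enough for Lemmas~\ref{lem:refine} and~\ref{lem:jump}. From now on, constants may depend on $A$, $R$ and $C_1$. We will choose large integers $N_0$, $T$ and $N$, in that order. The measure on $\Gamma(x_0,j_0,N)$ is the one given by Proposition~\ref{prop:random} for the exponent $p_1$.

For the initial marking, let $S_\gamma$ be the set of elements provided by Lemma~\ref{lem:support}(2). It has mass $\nu_0\geq c2^{N_0}$. Its type is $(1,\Sigma_0,\Sigma_0^{Q-1})$ with $\Sigma_0=C2^{N_0D}$, because $\|\cM f\|\leq\#S\cdot\|f\|$ for any marking. Thus its cost is at most $C_{N_0}$.

We perform $T$ steps. In each step, we first delete from each $S_\gamma$ the elements that violate the $R$-interior condition. We then apply Lemma~\ref{lem:refine} if $\Lambda\geq2^A$, and Lemma~\ref{lem:jump} otherwise. After $t$ steps, all marks have level within $C(1+t)$ of $j_0+N_0$. We take $N$ so large that Lemma~\ref{lem:support}(1) and Proposition~\ref{prop:random} apply to these levels for all $t\leq T$. The deletion at time $t$ then removes at most $C(1+t)$ elements from each $S_\gamma$.

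We claim that, if $N_0$ is large, then every deletion removes at most half of the mass. Suppose that this holds before time $t$, and let $\nu_t$ be the mass at time $t$. Each earlier step has at least doubled $\nu\Lambda$. A step using Lemma~\ref{lem:refine} has at least doubled $\nu$, and a step using Lemma~\ref{lem:jump} has divided $\nu$ by at most $2C_1$. If Lemma~\ref{lem:jump} has not been used, then $\nu_t\geq2^t\nu_0$. Otherwise, let $t_0$ be the last time at which it was used. At that time $\Lambda<2^A$, so $\nu_{t_0}\geq2^{t_0-A}\nu_0$. In either case,
\[\nu_t\geq2^{t-A-2}\nu_0/C_1\geq c2^{t+N_0}.\]
For $N_0$ large, independently of $t$ and $T$, this exceeds $2C(1+t)$. The claim follows.

A deletion thus multiplies the cost by at most $2^{p_1}$, so each step at least halves it. The final marking has cost at most $2^{-T}C_{N_0}$. On the other hand, it occupies at most $C(1+T)$ levels. Applying H\"older's inequality and Proposition~\ref{prop:random} on each level gives
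\[m\nu\leq\sum_{g\in S}\E\,|W_\gamma|(g)\leq C(1+T)\,\Sigma^{1/p_1}.\]
Since $m,\Lambda\geq1$, the final cost is at least $c(1+T)^{-p_1}$. This is a contradiction for large $T$. \qed

\section{The exponent two}\label{sec:two}

The second half of the next proof combines two known tools: percolation by random walls, as in Mukherjee--Recke \cite{MR23}, and the dimension of an invariant random subspace, as in Lyons \cite{Lyo09}.

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
If $b_2^{(2)}(G)=0$, then $\ell^2\oH^2(G)=0$, so $Q\leq2$ by Theorem~\ref{thm:formula}.

Suppose that $b_2^{(2)}(G)>0$ and that $G$ acts properly and cocompactly on a CAT(0) cube complex with base vertex $o$. Let $\omega$ be a random set containing each hyperplane independently with probability $\eps$. Say that $g,h\in G$ are {\it joined} if no hyperplane of $\omega$ separates $go$ from $ho$. This is an equivalence relation. The operators $\p$ and $\pi$ move supports a bounded distance; let $R$ be large compared with this distance. Call a $2$-cell based at $g$ {\it cut} if some element within distance $R$ of $g$ is not joined to $g$. A given cell is cut with probability at most $C\eps$.

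Let $\cH$ be the space of normal $2$-cycles in $\ell^2$. Let $P_\omega$ be the orthogonal projection onto the subspace of $\cH$ consisting of the cycles that vanish on all cut cells. The equivariant measurable fields $(T_\omega)$ of uniformly bounded operators on $\ell^2C_2(X)$ form a von Neumann algebra. It has the finite trace $\E\sum_\tau\la T_\omega\tau,\tau\ra$, where $\tau$ ranges over the cells based at $1$. The field $(P_\omega)$ is the meet of a projection of trace $b_2^{(2)}(G)$ with a projection whose complement has trace at most $C\eps$. So its trace is at least $b_2^{(2)}(G)-C\eps$. Fix $\eps>0$ so that this is positive, and fix $\tau$ based at $1$ with $\E\la P_\omega\tau,\tau\ra>0$.

Let $W_\omega$ be the restriction of $P_\omega\tau$ to the cells whose base vertices are joined to $1$. The base vertices of $W_\omega$ and of $P_\omega\tau-W_\omega$ are more than $R$ apart, so $W_\omega$ is again a normal cycle. Thus $W=\E W_\omega$ is a normal cycle with $W(\tau)>0$. The number of hyperplanes separating $o$ from $go$ is at least $c|g|-C$. Hence $g$ is joined to $1$ with probability at most $C2^{-c|g|}$, where the constants now depend on $\eps$. By the Cauchy--Schwarz inequality,
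\[\sum_{g\in G}2^{c|g|}\,|W|(g)^2\leq C\,\E\|W_\omega\|_2^2\leq C.\]
Since $G$ has at most exponential growth, H\"older's inequality shows that $W\in\ell^{p'}$ for some $p>2$. So $\ell^p\oH^2(G)\neq0$, and Corollary~\ref{cor:vanish} gives $Q\geq p>2$.
\end{proof}

\begin{thm}\cite[Theorem 1.1]{KL24}\label{thm:KL}
A hyperbolic, virtually compact special group $H$ is virtually free-by-cyclic if and only if $\cd_\Q H\leq2$ and $b_2^{(2)}(H)=0$. \qed
\end{thm}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Cubulated hyperbolic groups are virtually compact special by Agol \cite{Ago13}. By \cite{BM91}, a virtually free-by-cyclic hyperbolic group has boundary of dimension at most one, and $\dim\p G\leq1$ implies $\cd_\Q G\leq2$. Now combine Theorems~\ref{thm:betti} and~\ref{thm:KL}.
\end{proof}

\section{The boundary $\p G_\phi$}\label{sec:boundary}

We use three results on splittings and boundaries.

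\begin{thm}\cite[Corollary 2.7]{LT17}\label{thm:LT}
A torsion-free hyperbolic group has a finite hierarchy of splittings over trivial and infinite cyclic subgroups in which every terminal group is elementary, virtually Fuchsian, or one-ended with no cyclic splitting. All groups in the hierarchy are quasiconvex. \qed
\end{thm}

\begin{thm}\cite[Theorem 1.1]{CM22}\label{thm:CM}
Suppose that a hyperbolic group is not virtually free and splits as a graph of groups with elementary edge groups. Then its conformal dimension is the maximum of $1$ and the conformal dimensions of the infinite vertex groups. \qed
\end{thm}

\begin{thm}\cite{KK00}\label{thm:KK}
Let $H$ be a torsion-free one-ended hyperbolic group with no cyclic splitting and with $\dim\p H=1$. Then $\p H$ is a circle, a Sierpinski carpet, or a Menger curve. In the first two cases, $\chi(H)<0$. \qed
\end{thm}

\begin{Mainthm}
If $\phi$ is an injective endomorphism of $F_n$ and $G_\phi$ is hyperbolic, then $\Cdim\p G_\phi=2$, and $G_\phi$ has a quasiconvex subgroup whose boundary is a Menger curve of conformal dimension two.
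\end{Mainthm}

\begin{proof}
The mapping torus of a map of a rose representing $\phi$ is a finite aspherical $2$-complex with fundamental group $G_\phi$. So $G_\phi$ is torsion-free with $\cd G_\phi\leq2$, and all of its $L^2$-Betti numbers vanish by \cite[Theorem 1.39]{Luc02}. Theorem~\ref{thm:BP} gives $\Cdim\p G_\phi\geq2$, and Theorem~\ref{thm:betti} gives $\Cdim\p G_\phi\leq2$.

Consider the hierarchy of Theorem~\ref{thm:LT}. Suppose that a non-cyclic group in it has vanishing $L^2$-Betti numbers. That group is not a non-trivial free product, so the edge groups of its splitting are infinite cyclic. By the Mayer--Vietoris sequence, the vertex groups also have vanishing $L^2$-Betti numbers. By Theorem~\ref{thm:CM} and induction, there is a terminal group $H$ with $\Cdim\p H=2$ and with vanishing $L^2$-Betti numbers. This group is neither elementary nor virtually Fuchsian. It satisfies $\chi(H)=0$, and $\dim\p H=1$ by \cite{BM91}. By Theorem~\ref{thm:KK}, $\p H$ is a Menger curve. Since $H$ is quasiconvex, $\p H$ embeds quasisymmetrically in $\p G_\phi$.
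\end{proof}

The proof applies to every non-elementary hyperbolic group of cohomological dimension two whose $L^2$-Betti numbers vanish. We close by combining the Main Theorem with known results to show that the conformal dimension is attained for some automorphisms and not for others. The use of buildings in (2) follows \cite[Corollary 1.6]{KL24}.

\begin{prop}\label{prop:attain}
Let $\phi$ range over atoroidal automorphisms of free groups.
\begin{enumerate}
\item If $\phi$ is not fully irreducible, then $\p G_\phi$ does not attain its conformal dimension.
\item The groups $G_\phi$ whose boundaries attain their conformal dimension fall into infinitely many quasi-isometry classes.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), some power of $\phi$ preserves the conjugacy class of a proper free factor. The mapping torus $H$ of that factor is a quasiconvex subgroup of infinite index, as in the proof of the main theorem of \cite{AHS21}. Its limit set is therefore porous. If the conformal dimension of $\p G_\phi$ were attained, then that of $\p H$ would be strictly smaller \cite[Section 8]{CM22}. But both are equal to two.

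For (2), let $r\geq3$. Let $H_r$ be the graph product, over a cycle of length $2r$, of cyclic groups whose orders are alternately $a=2r$ and $b=2r-2$. It is cubulated, it is a uniform lattice in a thick right-angled Fuchsian building, and
\[\chi(H_r)=1-r(a+b-2)/(ab)=0.\]
The boundary of such a building has an Ahlfors regular Loewner metric, which attains the conformal dimension $Q$ \cite{BP00}. If $Q\geq2$, then the Loewner property gives $b_1^{(2)}(H_r)=0$ \cite{BP03}. If $Q<2$, then $b_2^{(2)}(H_r)=0$ by Corollary~\ref{cor:vanish}. Since $\chi(H_r)=0$, both numbers vanish in either case. So $H_r$ is virtually free-by-cyclic by Theorem~\ref{thm:KL}, and the free kernel has finite rank because $\chi(H_r)=0$ \cite{FH99}. Finally, quasi-isometric Fuchsian buildings with uniform lattices are isomorphic \cite{BP00,Xie06}, so the groups $H_r$ are pairwise not quasi-isometric.
\end{proof}

\begin{remark}
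We do not know whether the conformal dimension is attained for every fully irreducible atoroidal automorphism. Nor do we know whether the second statement of Theorem~\ref{thm:betti} holds without a cubulation; in that generality, Corollary~\ref{cor:vanish} gives only $\Cdim\p G\geq2$.
\end{remark}

\end{document}
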